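\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1in]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmrk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\wt}{\mathrm{wt}}
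\newcommand{\ent}[1]{\{\!\{#1\}\!\}}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\dv}{div}

\title[A Hartogs principle for Hilbert eigenvarieties]{A Hartogs principle for Hilbert eigenvarieties and the spectral halo at non-split primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the eigenvariety of overconvergent Hilbert modular forms near the boundary of weight space, for any totally real field $F$ and any prime $p$. We show that it has no spectral halo unless $p$ splits completely in $F$. The reason is a Hartogs principle in the weight variable. In the direction of a prime of local degree at least two, sections and endomorphisms of the sheaf of finite slope forms extend uniquely from the boundary, and irreducible components stay irreducible there. Thus if no prime above $p$ has local degree one, then every neighbourhood of the boundary sees exactly the same irreducible components as the whole eigenvariety.
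\end{abstract}

\section{Introduction}

The weight of a $p$-adic modular form is a point of a finite union of open unit discs, and the overconvergent eigenforms of finite slope are parametrised by a curve over these discs, the eigencurve of Coleman and Mazur \cite{CM}. Coleman's spectral halo describes this curve near the rim of the discs. There it should fall apart into infinitely many pieces, each finite over an annulus, on each of which the slope of $U_p$ is proportional to the valuation of the weight parameter. This was proved for $p=2$ and tame level one by Buzzard--Kilford \cite{BK}. For definite quaternion algebras over $\Q$, Liu--Wan--Xiao \cite{LWX} found a decomposition into finite pieces on which the ratio of the two valuations is bounded.

It is natural to ask for the same picture over a totally real field $F$. Families of overconvergent Hilbert modular forms were constructed by Andreatta--Iovita--Pilloni \cite{AIP,AIP3}. Birkbeck, Heuer and Williams \cite{BHW} recover them from perfectoid Hilbert modular varieties, for all $F$ and $p$, and mention the halo as an expected application. When $p$ splits completely in $F$, Ren and Zhao \cite{RZ} have extended the theorem of Liu--Wan--Xiao. For inert $p$, the computations of Birkbeck \cite{Bir} show very regular slopes at locally algebraic weights.

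In this article we show that there is no halo if $p$ does not split completely, and we describe what happens instead.

Let $g=[F:\Q]$, and for $\p\mid p$ let $n_\p=[F_\p:\Q_p]$. Once the central weight is fixed, weight space is a product $\W=\prod_{\p\mid p}\W_\p$, where $\W_\p$ is a finite union of open polydiscs of dimension $n_\p$. For a weight $w$, let $\|w\|_\p$ be the largest absolute value of its coordinates in $\W_\p$, and write $\|w\|_\p=p^{-v_\p(w)}$. For $r<1$, put
\[
\W_\p^{\geq r}=\{\|w\|_\p\geq r\}\subseteq \W_\p,\qquad \W^{\geq r}=\prod_{\p\mid p}\W_\p^{\geq r}.
\]
For totally split $p$, these are the boundary regions of \cite{RZ}. Let $\E\to\W$ be the cuspidal Hilbert eigenvariety of some tame level, and let $\E^{\geq r}$ be the preimage of $\W^{\geq r}$.

\begin{defn}\label{d:halo}
A subspace of $\E^{\geq r}$ has \emph{bounded normalised slopes} if there is a constant $C$ such that each of its points $z$ satisfies
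\[
v(U_\q(z))\leq C\, v_\q(\wt(z))\quad\text{for all }\q\mid p.
\]
We say that $\E$ \emph{has a halo} if, for some $r<1$, the space $\E^{\geq r}$ is a disjoint union of open and closed subspaces with bounded normalised slopes.
\end{defn}

This is weaker than Coleman's prediction, and is satisfied by the decompositions of \cite{LWX} and \cite{RZ}.

\begin{thm}\label{t:nohalo}
Suppose that $n_\p\geq 2$ for some $\p\mid p$, and let $r<1$.
\begin{enumerate}
\item An irreducible component of $\E^{\geq r}$ with bounded normalised slopes is ordinary at $\p$, that is, $|U_\p|=1$ on it.
\item The eigenvariety $\E$ does not have a halo.
\item On no connected component of $\W^{\geq r}$ is the Newton polygon of $U_p$ in weight $w$ a function of the numbers $v_\q(w)$, $\q\mid p$.
\end{enumerate}
\end{thm}

All our results hold equally for the eigenvariety of a totally definite quaternion algebra over $F$ which is split above $p$. Combining them with \cite{RZ}, we see that for odd $p$ such an eigenvariety has a halo \emph{if and only if $p$ splits completely in $F$}.

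Our main theorem says that at a non-split prime, passing to the boundary produces no new decomposition of any kind. Let $\M$ be the coherent sheaf of finite slope forms on $\E$. Put
\[
\widehat{\W}^{\geq r}=\prod_{n_\p=1}\W_\p^{\geq r}\times\prod_{n_\p\geq 2}\W_\p,
\]
and let $\widehat{\E}^{\geq r}$ be its preimage in $\E$. If no prime above $p$ has local degree one, this is all of $\E$.

\begin{thm}[Hartogs principle]\label{t:hartogs}
Suppose that $p$ does not split completely, and let $n$ be the smallest of the $n_\p$ that exceed $1$. Let $r<1$.
\begin{enumerate}
\item The restriction map $H^i(\widehat{\E}^{\geq r},\M)\to H^i(\E^{\geq r},\M)$ is bijective for $0\leq i\leq n-2$.
\item Every endomorphism of $\M$ over $\E^{\geq r}$ extends uniquely to $\widehat{\E}^{\geq r}$. In particular, so does every direct sum decomposition of $\M$.
\item Intersecting with $\E^{\geq r}$ gives a bijection from the irreducible components of $\widehat{\E}^{\geq r}$ to those of $\E^{\geq r}$.
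\end{enumerate}
\end{thm}

\begin{cor}\label{c:inert}
Suppose that $F\neq\Q$ has only one prime above $p$, and let $\cZ$ be a non-ordinary irreducible component of $\E$. Then for every $r<1$ the part of $\cZ$ over $\W^{\geq r}$ is non-empty and irreducible, and the function $v(U_p)/v_\p(\wt)$ is unbounded on it.
\end{cor}

\subsection{What is new}
For $n_\p\geq2$, analytic functions on $\W_\p^{\geq r}$ extend to $\W_\p$. This is the rigid analytic form of Hartogs' theorem, and is classical (see \cite{Lut} for much more general results). Theorem~\ref{t:nohalo} is deduced from it fairly directly. Theorem~\ref{t:hartogs} needs more, because $\E\to\W$ is not quasi-compact: the part of $\E$ that we remove contains points of arbitrarily large slope.
\begin{itemize}
\item For sections, we write $\M$ as the cokernel of $1-XU_p$ on entire series in $X$. Taking a cokernel usually loses one degree in a vanishing range for local cohomology, which would exclude primes of local degree two. Here nothing is lost, because $1-XU_p$ is injective on power series with coefficients in any module.
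\item For irreducible components, we extend the defining equations of hypersurfaces in $\W\times\A^1$ rather than the hypersurfaces themselves. The normalisation of these equations as Fredholm series goes back to Coleman--Mazur \cite[\S1.3]{CM} and Conrad \cite[\S4]{Con}. The device of multiplying $U_p$ by a unit of the Hecke algebra in order to separate points is also taken from \cite{CM}.
\end{itemize}

Let us say what we do not prove. We give no formula for the slopes at a non-split prime. Theorem~\ref{t:nohalo} concerns all weights near the boundary, so it does not decide Birkbeck's conjecture \cite[Conj.~1]{Bir} on locally algebraic weights, and it does not exclude a halo over a smaller region, such as a curve in $\W^{\geq r}$. Finally, we do not exclude components of $\E^{\geq r}$ that are finite over $\W^{\geq r}$ but have unbounded normalised slopes. For these we show only that the total slope of $U_\p$ is independent of the weight at $\p$ (Prop.~\ref{p:norm}).

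\subsection{Organisation}
In \S\ref{s:setup} we list the properties of $\E$ that we use and describe $\M$ as a cokernel. Parts (1) and (2) of Theorem~\ref{t:hartogs} are proved in \S\ref{s:sections}, and part (3) in \S\ref{s:components}. Theorem~\ref{t:nohalo} and Corollary~\ref{c:inert} are proved in \S\ref{s:slopes}.

\subsection{Notation}
We work with rigid spaces over $\C_p$, and points are $\C_p$-points. The valuation $v$ satisfies $v(p)=1$. All radii lie in $p^{\Q}$. Irreducible components are those of \cite{Con}, so they correspond to the connected components of the normalisation. We give them the reduced structure.

The coordinate on $\A^1$ is $X$, and $\D_\rho\subseteq\A^1$ is the closed disc of radius $\rho$. For a Banach space $S$, we write $S\ent{X}\subseteq S[[X]]$ for the series that converge on every $\D_\rho$. If $\cZ$ is a space over $\W$ and $\U\subseteq\W$ is open, then $\cZ_\U$ is the preimage of $\U$. An affinoid is called \emph{standard} if it is a product of closed discs and closed annuli centred at the origin, where annuli of width zero are allowed.

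\section{Hilbert eigenvarieties}\label{s:setup}
This section fixes the input from the theory of Hilbert modular forms. The main point is Lemma~\ref{l:coker}.

\subsection{Weight space}
Let $\OO_p=\OO_F\otimes\Z_p$. A weight for $\mathrm{Res}_{F/\Q}\mathrm{GL}_2$ is a pair $(w,t)$ of characters of $\OO_p^\times$ and $\Z_p^\times$, and the corresponding automorphy factor is given by $\kappa=w^2\cdot(t^{-1}\circ N_{F/\Q})$; see \cite[\S6.1]{BHW}. We fix $\nu\in\Z$ and take $t(x)=x^\nu$ throughout. Thus $\W$ is the space of continuous characters $w$ of $\OO_p^\times$.

For each $\p\mid p$, write $\OO_\p^\times$ as the product of a finite group and $\Z_p^{n_\p}$. If $\gamma_1,\dots,\gamma_{n_\p}$ is a basis of the second factor, then the functions $T_i=w(\gamma_i)-1$ identify each connected component of $\W_\p$ with the open unit polydisc, and $\|w\|_\p=\max_i|T_i(w)|$. We write $w=(w_\p,w^\p)$ according to $\W=\W_\p\times\W^\p$, where $\W^\p=\prod_{\q\neq\p}\W_\q$.

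\subsection{Families of cusp forms}
Fix a tame level $N\geq4$ prime to $p$. Let $\HH$ be the commutative $\C_p$-algebra generated by the Hecke operators away from $Np$ and by the $U_\q$ for $\q\mid p$, in their usual integral normalisation. Put $U_p=\prod_\q U_\q^{e_\q}$, where $e_\q$ is the ramification index.

For each affinoid open $\U\subseteq\W$ there is a Banach $\OO(\U)$-module $S_\U$ of overconvergent cusp forms, with a radius of overconvergence that is small enough for $\U$. It is a direct summand of an orthonormalisable module, $\HH$ acts on it continuously, and $U_p$ is compact. This is due to Andreatta--Iovita--Pilloni \cite{AIP,AIP3}, and by the comparison theorems of \cite{BHW} one may use the perfectoid definition of $S_\U$ instead. The finite slope part does not depend on the radius. When we work inside a fixed $\U$, we keep the radius fixed, so that $S_{\U'}=S_\U\widehat\otimes_{\OO(\U)}\OO(\U')$ for $\U'\subseteq\U$. For a totally definite quaternion algebra, one uses the modules of \cite[Part~III]{Buz}.

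The eigenvariety machine \cite[\S5]{Buz} produces from these modules the space $\wt:\E\to\W$ and the coherent sheaf $\M$. We use the following standard facts.
\begin{enumerate}[(E1)]
\item The map $\pi=(\wt,U_p^{-1}):\E\to\W\times\A^1$ is finite, and $\E$ is equidimensional of dimension $g$ \cite[Prop.~6.4.2]{Che}.
\item The points of weight $w$ are the systems of $\HH$-eigenvalues with $U_p\neq0$ occurring in the fibre of $S_\U$ at $w$ \cite[\S5]{Buz}. Hence $\HH$ separates the points of a given weight, and each $h\in\HH$ is bounded on $\E_\U$ by its operator norm on $S_\U$.
\item Each $U_\q$ is a nowhere vanishing function on $\E$ with $|U_\q|\leq1$.
\item Let $k\geq3$ with $k\equiv\nu \bmod 2$, let $\psi$ be a character of $\OO_p^\times$ of finite order, and put $w_{k,\psi}=\psi\cdot N_{F/\Q}^{(k+\nu)/2}$. Let $\mathfrak m$ be an ideal which is divisible by the conductor of $\psi^2$ and whose prime factors are exactly the primes above $p$. Consider the classical cusp forms of parallel weight $k$ and tame level $N$ on which $\Gamma_0(\mathfrak m)$ acts through $\gamma=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)\mapsto\psi(\det\gamma)\psi(d)^{-2}$. The finite slope part of this space embeds into that of the overconvergent forms of weight $w_{k,\psi}$.
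\end{enumerate}
Only (E1) and (E2) enter the proof of Theorem~\ref{t:hartogs}.

\subsection{Finite slope forms as a cokernel}
The next lemma is a reformulation of the construction of $\M$. The same point of view underlies Emerton's definition of the finite slope part in \cite{Eme}.

\begin{lem}\label{l:coker}
For every affinoid open $\U\subseteq\W$ there is an exact sequence
\[
0\to S_\U\ent{X}\xrightarrow{\,1-XU_p\,}S_\U\ent{X}\to H^0(\E_\U,\M)\to0,
\]
compatible with restriction to affinoid opens of $\U$. Moreover $H^i(\E_\U,\M)=0$ for $i>0$.
\end{lem}

\begin{proof}
The space $\U\times\A^1$ is quasi-Stein and $\pi$ is finite, so the last statement is Kiehl's Theorem~B \cite{Kie}.

For an affinoid open of $\U\times\A^1$ with ring $R$, let $\mathcal C(R)$ be the cokernel of $1-XU_p$ on $S_R=S_\U\widehat\otimes R$. We first show that $\mathcal C$ is a coherent sheaf. Adding a direct summand on which $U_p=0$ does not change $\mathcal C$, so for this we may assume that $S_\U$ is orthonormalisable. Let $R=\OO(\U\times\D_\rho)$. By compactness, $XU_p=\chi+\theta$, where $\|\chi\|<1$ and $\theta$ has image in the span $R^m$ of finitely many basis vectors. Then
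\[
1-XU_p=(1-ab)(1-\chi),
\]
where $a:R^m\to S_R$ is the inclusion and $b=\theta(1-\chi)^{-1}:S_R\to R^m$. The maps $a$ and $b$ induce mutually inverse isomorphisms between $\coker(1-ba)$ and $\coker(1-ab)=\mathcal C(R)$. This description commutes with base change to affinoid subdomains, so $\mathcal C$ is coherent.

Let $P=\det(1-XU_p)$. The Fredholm resolvent $P\cdot(1-XU_p)^{-1}$ is entire, so $P$ kills $\mathcal C$. Thus $\mathcal C$ is a sheaf on the spectral variety $\{P=0\}$. By \cite[\S\S3--5]{Buz}, this variety is admissibly covered by affinoids $\Y=\mathrm{Sp}\,\OO(\U')[X]/(Q)$, where $\U'\subseteq\U$ is affinoid and $Q$ is a polynomial factor of $P$ over $\U'$, with constant term $1$ and invertible leading coefficient, that is coprime to $P/Q$. Put $Q^*(X)=X^{\deg Q}Q(X^{-1})$. Then $S_{\U'}=S'\oplus S''$, where $Q^*(U_p)$ is zero on $S'$ and invertible on $S''$. By construction $\pi_*\M(\Y)=S'$, with $X$ acting as $U_p^{-1}$.

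On the other hand, $\mathcal C(\Y)=S_{\U'}[X]/(Q,1-XU_p)$. On this module $U_p=X^{-1}$, so $Q^*(U_p)=0$. Hence $S''$ contributes nothing to it, and $S'$ contributes $S'$. These identifications are induced by the natural map $S_{\U'}\to\mathcal C(\Y)$, so they are compatible with restriction. Therefore $\mathcal C=\pi_*\M$.

Finally, $1-XU_p$ is injective on $S_\U\widehat\otimes\OO(\U\times\D_\rho)$, as it is invertible on $S_\U[[X]]$. We obtain a short exact sequence for each $\rho$. Its left-hand terms are Banach spaces, and the transition maps between them have dense image. By the Mittag-Leffler theorem, the inverse limit over $\rho$ is exact.
\end{proof}

\section{Extension of sections from the boundary}\label{s:sections}
In this section and the next we work at one prime at a time. Fix $\p\mid p$ with $n_\p\geq2$, and write $n=n_\p$ for the moment. Fix a connected component of $\W_\p$, with coordinates $T_1,\dots,T_n$. For $r\leq s<1$, consider the closed polydisc and its shell
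\[
\B=\{\max_i|T_i|\leq s\},\qquad \B^{\geq r}=\{r\leq\max_i|T_i|\leq s\}.
\]
Let $\V\subseteq\W^\p$ be an affinoid open. For $I\subseteq\{1,\dots,n\}$, let $\U_I\subseteq\B\times\V$ be the affinoid on which $|T_i|\geq r$ for all $i\in I$. Then $\U_\emptyset=\B\times\V$, and the $\U_{\{i\}}$ cover $\B^{\geq r}\times\V$.

\subsection{Laurent expansions}
For a Banach $\OO(\B\times\V)$-module $S$, let $C^\bullet(S)$ be the augmented \v{C}ech complex of this cover:
\[
C^j(S)=\bigoplus_{|I|=j}S\widehat\otimes\,\OO(\U_I),\qquad 0\leq j\leq n.
\]

\begin{lem}\label{l:laurent}
Let $S$ be a direct summand of an orthonormalisable module. Then $C^\bullet(S)$ and $C^\bullet(S)\ent{X}$ have cohomology only in degree $n$, and the natural map
\[
H^n\big(C^\bullet(S)\ent{X}\big)\to H^n\big(C^\bullet(S)\big)[[X]]
\]
is injective.
\end{lem}

\begin{proof}
The statements pass to direct summands, so we may assume that $S$ is orthonormalisable.

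Suppose first that $S=\OO(\B\times\V)$. The ring $\OO(\U_I)$ consists of the series $\sum_{a\in\Z^n}c_aT^a$ with $c_a\in\OO(\V)$, such that $c_a=0$ unless $a_i\geq0$ for all $i\notin I$, and
\[
\|c_a\|\prod_{a_i\geq0}s^{a_i}\prod_{a_i<0}r^{a_i}\longrightarrow0.
\]
The weight attached to $c_a$ does not depend on $I$. Sorting the monomials by the set $J=\{i:a_i<0\}$ therefore gives $\OO(\U_I)=\bigoplus_{J\subseteq I}O_J$, with Banach spaces $O_J$ that do not depend on $I$.

A general orthonormalisable $S$ has the same decomposition, with $O_J$ replaced by the space $S_J$ of families in $O_J$ that are indexed by a basis and tend to zero. So
\[
C^\bullet(S)=\bigoplus_J S_J\otimes_\Z K_J^\bullet,\qquad C^\bullet(S)\ent{X}=\bigoplus_JS_J\ent{X}\otimes_\Z K_J^\bullet,
\]
where $K_J^\bullet$ has one copy of $\Z$ in degree $|I|$ for each $I\supseteq J$. Up to a shift, $K_J^\bullet$ is a tensor product of $n-|J|$ copies of $\Z\xrightarrow{\sim}\Z$. It is thus contractible unless $J=\{1,\dots,n\}$. For this $J$ it is $\Z$ in degree $n$, and the map in the lemma is the inclusion $S_J\ent{X}\subseteq S_J[[X]]$.
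\end{proof}

As $n\geq2$, the vanishing in degrees $0$ and $1$ for $S=\OO(\B\times\V)$ is Hartogs' theorem:
\begin{equation}\label{e:hartogs}
\OO(\B\times\V)=\OO(\B^{\geq r}\times\V),\qquad \OO(\B\times\V\times\A^1)=\OO(\B^{\geq r}\times\V\times\A^1).
\end{equation}
The same proof gives \eqref{e:hartogs} when $\V$ is a point.

\subsection{Sections and endomorphisms}

\begin{prop}\label{p:sections}
The relative cohomology of $\M$ for the inclusion $\E_{\B^{\geq r}\times\V}\subseteq\E_{\B\times\V}$ vanishes in degrees less than $n$. In particular,
\[
H^0(\E_{\B\times\V},\M)=H^0(\E_{\B^{\geq r}\times\V},\M).
\]
\end{prop}

\begin{proof}
By Lemma~\ref{l:coker}, the sheaf $\M$ is acyclic on each $\E_{\U_I}$. So the relative cohomology is computed by the complex $C^\bullet(\M)$ with terms $\bigoplus_{|I|=j}H^0(\E_{\U_I},\M)$. With $S=S_{\B\times\V}$, the same lemma gives an exact sequence of complexes
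\[
0\to C^\bullet(S)\ent{X}\xrightarrow{\,1-XU_p\,}C^\bullet(S)\ent{X}\to C^\bullet(\M)\to0.
\]
By Lemma~\ref{l:laurent}, we get $H^j(C^\bullet(\M))=0$ for $j<n-1$, and
\[
H^{n-1}(C^\bullet(\M))=\ker\Big(1-XU_p\ \Big|\ H^n\big(C^\bullet(S)\ent{X}\big)\Big).
\]
The module on the right embeds into $H^n(C^\bullet(S))[[X]]$, on which $1-XU_p$ has the inverse $\sum_{j\geq0}X^jU_p^j$. So the kernel is zero.
\end{proof}

\begin{prop}\label{p:endo}
Every endomorphism $u$ of $\M$ over $\E_{\B^{\geq r}\times\V}$ extends uniquely to $\E_{\B\times\V}$.
\end{prop}

\begin{proof}
By Kiehl's Theorem~A \cite{Kie} and the finiteness of $\pi$, every coherent sheaf on $\E_{\B\times\V}$ is generated by its global sections. Together with Prop.~\ref{p:sections}, this shows:
\begin{equation}\label{e:nosub}
\text{a coherent subsheaf of $\M$ on $\E_{\B\times\V}$ that vanishes over $\B^{\geq r}\times\V$ is zero.}
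\end{equation}
Applying this to the image of the difference of two extensions gives uniqueness.

For a global section $m$ of $\M$ on $\E_{\B\times\V}$, let $\tilde u(m)$ be the extension of $u(m)$ given by Prop.~\ref{p:sections}. Let $\mathcal G\subseteq\M\oplus\M$ be the subsheaf generated by all the sections $(m,\tilde u(m))$. It is coherent, since affinoid algebras are noetherian. Over $\B^{\geq r}\times\V$ it is the graph of $u$. The first projection $\mathcal G\to\M$ is surjective by Theorem~A, and its kernel is zero by \eqref{e:nosub}. Hence $\mathcal G$ is the graph of an endomorphism that extends $u$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:hartogs}, parts (1) and (2)]
Let $\Omega\subseteq\W^\p$ be an admissible open. Cover $\W_\p\times\Omega$ admissibly by affinoids $\B\times\V$, letting the component of $\W_\p$, the radius $s$ and the affinoid $\V\subseteq\Omega$ vary. Non-empty finite intersections of these are of the same form, and their intersections with $\W_\p^{\geq r}\times\Omega$ are the spaces $\B^{\geq r}\times\V$.

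By Prop.~\ref{p:sections} and the spectral sequence of this cover, the relative cohomology of $\M$ for
\[
\E_{\W_\p^{\geq r}\times\Omega}\subseteq\E_{\W_\p\times\Omega}
\]
vanishes in degrees less than $n_\p$. So restriction is bijective on $H^i$ for $i\leq n_\p-2$. The extensions of an endomorphism given by Prop.~\ref{p:endo} glue, because they are unique. We pass from $\W^{\geq r}$ to $\widehat\W^{\geq r}$ by applying these two statements to each prime with $n_\p\geq2$ in turn. By uniqueness, the extension of an idempotent is an idempotent, which gives the statement about decompositions.
\end{proof}

\section{Irreducible components near the boundary}\label{s:components}
We keep the notation of \S\ref{s:sections}, but now take $\V$ to be standard. Then every $\U_I$ is standard. We first treat hypersurfaces in $\B\times\V\times\A^1$, and then reduce the case of $\E$ to this one.

\subsection{Fredholm hypersurfaces}
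The following is a special case of the results of \cite[\S4]{Con}. We give the short proof.

\begin{lem}\label{l:equation}
Let $\U$ be a standard affinoid and let $\Y$ be an effective divisor on $\U\times\A^1$ that does not meet $\{X=0\}$. Then there is a unique $Q\in1+X\OO(\U)\ent{X}$ with $\dv Q=\Y$.
\end{lem}

\begin{proof}
An entire function on $\A^1$ without zeros is constant, which gives uniqueness.

By a theorem of van der Put \cite[Thm.~3.25]{vdP}, every line bundle on a product of closed discs and closed annuli is trivial. So on $\U\times\D_\rho$ the divisor $\Y$ has an equation $Q_\rho$. Its value at $X=0$ is a unit on $\U$, which we may take to be $1$. For $\rho'\geq\rho$, the quotient $Q_{\rho'}/Q_\rho=1+\sum_{j\geq1}u_jX^j$ is a unit on $\U\times\D_\rho$, so $|u_j|\leq\rho^{-j}$ at every point of $\U$. For $\rho_0<\rho$ it follows that
\[
|Q_{\rho'}/Q_\rho-1|\leq\rho_0/\rho\quad\text{on }\U\times\D_{\rho_0}.
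\]
Hence the $Q_\rho$ converge as $\rho\to\infty$ to an entire series $Q$, and $Q/Q_\rho$ is a unit on $\U\times\D_{\rho_0}$ for $\rho>\rho_0$. Thus $\dv Q=\Y$.
\end{proof}

\begin{prop}\label{p:hypersurface}
Let $\Y\subseteq\B\times\V\times\A^1$ be an irreducible closed analytic subset of codimension one that does not meet $\{X=0\}$. Then $\Y_{\B^{\geq r}\times\V}$ is non-empty and irreducible.
\end{prop}

\begin{proof}
View $\Y$ as a reduced divisor and write $\Y=\dv Q$ as in Lemma~\ref{l:equation}. We have $Q\neq1$, and by \eqref{e:hartogs} this remains true over $\B^{\geq r}\times\V$. So $Q$ has a zero there.

Suppose that $\Y_{\B^{\geq r}\times\V}=\Y_1+\Y_2$ with non-zero effective divisors $\Y_1$ and $\Y_2$. Lemma~\ref{l:equation} gives equations for $\Y_1$ and $\Y_2$ over each $\U_{\{i\}}$. By uniqueness, these agree over the $\U_{\{i,j\}}$, and they glue to series $Q_1,Q_2\neq1$ on $\B^{\geq r}\times\V\times\A^1$ with constant term $1$ and $Q=Q_1Q_2$. By \eqref{e:hartogs}, both $Q_1$ and $Q_2$ extend to $\B\times\V\times\A^1$, and the identity $Q=Q_1Q_2$ persists. Then $\Y=\dv Q_1+\dv Q_2$ with both terms non-zero. This is impossible, as $\Y$ is reduced and irreducible.
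\end{proof}

\subsection{From hypersurfaces to the eigenvariety}
Different components of $\E$ can have the same image under $\pi$. To separate them we perturb $\pi$.

\begin{lem}\label{l:perturb}
Let $\U\subseteq\W$ be a standard affinoid and let $h$ be a function on $\E_\U$ with $\sup|h|<1$. Then
\[
\pi_h=\big(\wt,\,((1+h)U_p)^{-1}\big):\E_\U\to\U\times\A^1
\]
is finite.
\end{lem}

\begin{proof}
As $|1+h|=1$ everywhere, the preimages of $\U\times\D_\rho$ under $\pi$ and $\pi_h$ are the same affinoid. The pullbacks of $X$ under the two maps differ on it by a function of supremum norm less than $\rho$. So $\pi$ and $\pi_h$ induce the same map on reductions. A morphism of affinoids is finite if and only if its reduction is finite \cite[6.3.5, Thm.~1]{BGR}, and $\pi$ is finite.
\end{proof}

\begin{prop}\label{p:irreducible}
Let $\cZ$ be an irreducible component of $\E_{\B\times\V}$. Then $\cZ_{\B^{\geq r}\times\V}$ is non-empty and irreducible.
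\end{prop}

\begin{proof}
Let $h$ be as in Lemma~\ref{l:perturb} for $\U=\B\times\V$. By that lemma and (E1), the image $\pi_h(\cZ)$ is closed, irreducible and of codimension one. It does not meet $\{X=0\}$, so Prop.~\ref{p:hypersurface} applies to it. Taking $h=0$ shows that $\cZ_{\B^{\geq r}\times\V}$ is non-empty.

Suppose that $\cZ_{\B^{\geq r}\times\V}$ has two distinct irreducible components $\cZ'$ and $\cZ''$. Both have dimension $g$. Choose a point $z'\in\cZ'\setminus\cZ''$, and let
\[
\Sigma=\{z\in\cZ'':\ \wt(z)=\wt(z'),\ |U_p(z)|=|U_p(z')|\}.
\]
This set is finite, since $U_p$ is compact. By (E2), and because a $\C_p$-vector space is not a finite union of proper subspaces, there is $h_0\in\HH$ with $h_0(z)\neq h_0(z')$ for all $z\in\Sigma$. For each $z\in\Sigma$, the equation
\[
(1+ch_0(z))\,U_p(z)=(1+ch_0(z'))\,U_p(z')
\]
then holds for at most one $c\in\C_p$. Choose $c$ different from these finitely many values, and so small that $h=ch_0$ satisfies $\sup|h|<1$ on $\E_{\B\times\V}$. This is possible by (E2).

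Now $\pi_h(\cZ'')$ is a closed analytic subset of dimension $g$ of the part of $\pi_h(\cZ)$ over $\B^{\geq r}\times\V$. That part is irreducible of dimension $g$ by Prop.~\ref{p:hypersurface}, so the two are equal. Hence $\pi_h(z')=\pi_h(z)$ for some $z\in\cZ''$. As $|1+h|=1$, this point $z$ lies in $\Sigma$, contradicting the choice of $c$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:hartogs}, part (3)]
For an admissible open $\Omega\subseteq\W$, let $\mathcal I(\Omega)$ be the Boolean algebra of idempotent functions on the normalisation of $\E_\Omega$. Its atoms are the irreducible components of $\E_\Omega$. Normalisation commutes with passing to open subspaces, so $\mathcal I$ is a sheaf. Prop.~\ref{p:irreducible} says that
\[
\mathcal I(\B\times\V)\to\mathcal I(\B^{\geq r}\times\V)
\]
is an isomorphism for all standard $\V$.

Let $\Omega\subseteq\W^\p$ be a product whose factors are of the form $\W_\q$ or $\W_\q^{\geq r}$. It has an admissible cover by standard affinoids, and non-empty intersections of these are again standard. By the sheaf property, $\mathcal I(\W_\p\times\Omega)\to\mathcal I(\W_\p^{\geq r}\times\Omega)$ is an isomorphism. Applying this to each prime with $n_\p\geq2$ in turn, we obtain $\mathcal I(\widehat\W^{\geq r})=\mathcal I(\W^{\geq r})$.
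\end{proof}

\begin{rmrk}
Sections \ref{s:sections} and \ref{s:components} use nothing about Hilbert modular forms beyond the input of the eigenvariety machine. They apply unchanged to any eigenvariety built by that machine over a product of open polydiscs, in the direction of any factor of dimension at least two. For a factor of dimension one, the cohomology in Lemma~\ref{l:laurent} sits in degree one, and already \eqref{e:hartogs} is false. This is what leaves room for the decompositions of \cite{LWX} and \cite{RZ}.
\end{rmrk}

\section{Slopes near the boundary}\label{s:slopes}
We now prove Theorem~\ref{t:nohalo}. We continue to fix $\p\mid p$ with $n_\p\geq2$. We shall use repeatedly that a nowhere vanishing function on a closed polydisc has constant absolute value.

\subsection{Components of finite degree}

\begin{prop}\label{p:norm}
Let $\cZ$ be an irreducible component of $\E^{\geq r}$ that is finite over $\W^{\geq r}$, and let $\Omega$ be the connected component of $\W^{\geq r}$ over which it lies. Then there are an integer $d\geq1$ and multiplicities $m_z\geq1$ for $z\in\cZ$, with sum $d$ over each fibre, such that
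\[
\sigma(w)=\sum_{z\in\cZ,\ \wt(z)=w}m_z\,v(U_\p(z)),\qquad w=(w_\p,w^\p)\in\Omega,
\]
does not depend on $w_\p$.
\end{prop}

\begin{proof}
Let $\U\subseteq\Omega$ be a standard affinoid. Then $A=\OO(\U)$ is a normal domain. As $\cZ_\U$ is reduced, finite over $\U$ and of pure dimension $g$, the finite $A$-algebra $\OO(\cZ_\U)$ is torsion-free. Its rank $d$ is independent of $\U$, since $\Omega$ is connected.

Let $\chi$ be the characteristic polynomial of $U_\p$ on $\OO(\cZ_\U)\otimes_A\mathrm{Frac}(A)$, and let $\mu$ be its minimal polynomial. By normality, both have coefficients in $A$. They have the same irreducible factors, and $A[Y]/(\mu)\to\OO(\cZ_\U)$ is finite and injective. So for each $w\in\U$, the roots of $\chi$ at $w$ are exactly the values $U_\p(z)$ at the points $z\in\cZ$ of weight $w$.

We can make this more precise. The completion of $\OO(\cZ_\U)$ at $w$ is the product of the complete local rings at these points. Let $m_z\geq1$ be the rank of the factor at $z$ over the complete local ring of $A$ at $w$. The characteristic polynomial of $U_\p$ on that factor reduces to $(Y-U_\p(z))^{m_z}$, by the argument just given. Hence $\chi$ specialises at $w$ to $\prod_z(Y-U_\p(z))^{m_z}$.

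The constant terms of the polynomials $\chi$ glue to a function $c$ on $\Omega$ with $v(c(w))=\sigma(w)$. By (E3), it vanishes nowhere. Fix $w^\p$. By \eqref{e:hartogs}, both $c(\cdot,w^\p)$ and its inverse extend from $\B^{\geq r}$ to $\B$, for every $s$. So $|c(\cdot,w^\p)|$ is constant.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:nohalo}, part (1)]
Let $\cZ$ be an irreducible component of $\E^{\geq r}$ with bounded normalised slopes, and let $C$ be as in Definition~\ref{d:halo}.

We first check that $\cZ$ is finite over $\W^{\geq r}$. The numbers $v_\q(w)$ are bounded on $\W^{\geq r}$, so $v(U_p)$ is bounded on $\cZ$. For an affinoid $\U\subseteq\W^{\geq r}$, the finite map $\pi:\cZ_\U\to\U\times\A^1$ therefore has image in some $\U\times\D_\rho$. It follows that $\cZ_\U$ is affinoid, and also that $\cZ_\U\to\U\times\mathbb P^1$ is finite. So $\cZ_\U\to\U$ is a proper map of affinoids, and hence is finite.

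By (E3) and the choice of $C$, the function $\sigma$ of Prop.~\ref{p:norm} satisfies
\[
0\leq\sigma(w)\leq dC\,v_\p(w).
\]
It is independent of $w_\p$, while $v_\p(w)$ can be made arbitrarily small by varying $w_\p$. So $\sigma=0$. All terms of the sum defining $\sigma$ are non-negative, and therefore $v(U_\p)=0$ on $\cZ$.
\end{proof}

\subsection{Non-ordinary components}

\begin{lem}\label{l:nonordinary}
\leavevmode
\begin{enumerate}
\item The locus $|U_\p|=1$ is open and closed in $\E$.
\item For every $r<1$, the space $\E^{\geq r}$ contains a point with $|U_\p|<1$.
\end{enumerate}
\end{lem}

\begin{proof}
Part (1) is familiar from Hida theory, but it can also be seen directly. Let $\Y\subseteq\Y'$ be closed polydiscs in a component of $\W\times\A^1$, where each radius of $\Y$ is strictly smaller than the corresponding radius of $\Y'$. By (E3), the function $U_\p$ is power-bounded on $\pi^{-1}(\Y')$, so it satisfies a monic equation with power-bounded coefficients in $\OO(\Y')$. These coefficients reduce to constants on $\Y$. So the reduction of $U_\p$ on $\pi^{-1}(\Y)$ is algebraic over the residue field of $\C_p$, and is thus locally constant. The spaces $\pi^{-1}(\Y)$ cover $\E$ admissibly, which proves (1).

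For (2), take $\psi=1$ and $k$ large in (E4), so that there is a cuspidal eigenform of parallel weight $k$ and level prime to $p$. The valuations of the two roots of its Hecke polynomial at $\p$ add up to $(k-1)v(N\p)>0$. One of its $p$-stabilisations is therefore a point of $\E$ with $|U_\p|<1$. Let $\cZ$ be an irreducible component of $\E$ through this point. By (1), we have $|U_\p|<1$ on all of $\cZ$.

It remains to see that $\cZ$ meets $\E^{\geq r}$. Let $\U\subseteq\W$ be a closed polydisc of radius at least $r$ over which $\cZ$ is non-empty. By Lemma~\ref{l:equation}, we have $\pi(\cZ_\U)=\dv Q$ with $Q\neq1$. A non-zero function on $\U$ does not vanish identically on the non-empty open subspace $\U\cap\W^{\geq r}$. So $Q$ is non-constant at some weight in $\W^{\geq r}$, and has a zero there.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:nohalo}, part (2)]
Suppose that $\E^{\geq r}$ is a disjoint union of open and closed subspaces with bounded normalised slopes. Each irreducible component lies in one of them, and so is ordinary at $\p$ by part (1). This contradicts Lemma~\ref{l:nonordinary}(2).
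\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:inert}]
Here $\widehat\E^{\geq r}=\E$, so the part of $\cZ$ over $\W^{\geq r}$ is non-empty and irreducible by Theorem~\ref{t:hartogs}(3). By Lemma~\ref{l:nonordinary}(1), it contains no ordinary point. By Theorem~\ref{t:nohalo}(1), its normalised slopes are unbounded.
\end{proof}

\subsection{Newton polygons}
Write $\det(1-XU_p)=\sum_jc_jX^j$ with $c_j\in\OO(\W)$, and let $\mathrm{NP}(w)$ be the Newton polygon of this series in weight $w$.

\begin{lem}\label{l:sphere}
Fix $w^\p\in\W^\p$. If $\mathrm{NP}(\cdot,w^\p)$ is constant on the sphere $\B^{\geq s}=\{\max_i|T_i|=s\}$, then it is constant on the polydisc $\B$ of radius $s$.
\end{lem}

\begin{proof}
Let $\mathcal N$ be the common polygon on the sphere. For every $j$ we have $v(c_j)\geq\mathcal N(j)$ on the sphere. A function on $\B$ attains its supremum norm on the sphere, so the same inequality holds on $\B$.

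If $j$ is the abscissa of a vertex of $\mathcal N$, then $v(c_j)=\mathcal N(j)$ on the sphere, and in particular $c_j$ is invertible there. By \eqref{e:hartogs} with $r=s$, it is invertible on $\B$. So $v(c_j)=\mathcal N(j)$ on all of $\B$. Thus the Newton polygon at every point of $\B$ is $\mathcal N$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:nohalo}, part (3)]
Fix a connected component of $\W$ and a weight $k$ as in (E4). For $\q\neq\p$, fix a finite order character $\psi_\q$ of $\OO_\q^\times$ with $\psi_\q^2$ ramified, such that the $\q$-part of $w_{k,\psi}$ lies in the chosen component and in $\W_\q^{\geq r}$. This determines a point $w^\p$. Let $\psi_\p$ run through finite order characters of $\OO_\p^\times$ of growing conductor for which $w_{k,\psi}$ lies in the chosen component.

Take $\mathfrak m$ in (E4) to be the conductor of $\psi^2$. The dimension of the classical space tends to infinity with the norm of $\mathfrak m$, by the dimension formula for cusp forms \cite{Shi}. Up to a twist, the character of these forms is primitive of conductor $\mathfrak m$. So by Atkin--Lehner theory, each eigenvalue of $U_\q$ on them divides $(N\q)^{k-1}$. All slopes of $U_p$ on the classical space are therefore at most $g(k-1)$.

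It follows that the number of slopes of $\mathrm{NP}(w_{k,\psi})$ that are at most $g(k-1)$ is unbounded as $\psi_\p$ varies. For any single weight this number is finite. So there are two points in the chosen component of $\W_\p$ at which $\mathrm{NP}(\cdot,w^\p)$ takes different values.

Let $s\geq r$ be so close to $1$ that $\B$ contains both points. By Lemma~\ref{l:sphere}, the polygon $\mathrm{NP}(\cdot,w^\p)$ is not constant on $\B^{\geq s}$. All the weights in $\B^{\geq s}\times\{w^\p\}$ lie in the same component of $\W^{\geq r}$ and have the same invariants $v_\q$, which proves the claim.
\end{proof}

\end{document}
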